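\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{deft}[thm]{Definition}
\newtheorem{conj}{Conjecture}
\newtheorem{question}[conj]{Question}

\newcommand{\Pa}{\mathcal{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Zf}{Z_{\mathrm{few}}}
\newcommand{\Zl}{Z_{\mathrm{long}}}

\title{Growing uniform integer partitions one box at a time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this article, we construct a Markov chain on Young diagrams which adds one box at each step and whose state at time $n$ is exactly uniform over the partitions of $n$, for every sufficiently large $n$. Equivalently, we prove that Young's lattice has the normalized matching property between any two sufficiently high consecutive ranks. This settles the uniform growth problem for integer partitions apart from finitely many ranks, which we do not treat. The proof starts from independent birth processes with prescribed marginals, as in Corsini's continuous-time Mallows process, and changes their clock until it counts boxes.
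\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $\Pa_n$ be the set of partitions of the integer $n$ and let $p(n)=|\Pa_n|$. We list the parts of a partition as $\lambda_1\geq\lambda_2\geq\ldots$, padded with zeros, and identify it with its Young diagram, which has $|\lambda|$ boxes. Let $m_k(\lambda)$ be the number of parts equal to $k$, let $\ell(\lambda)$ be the number of non-zero parts, and let $d(\lambda)$ be the number of distinct non-zero parts. For example, $(4,2,2,1)$ has $m_2=2$, $\ell=4$ and $d=3$. Write $\lambda\nearrow\mu$ if $\mu$ is obtained from $\lambda$ by adding one box; these are the cover relations of \textit{Young's lattice}.

A \textit{growth process} is a random sequence $\lambda^{(0)}\nearrow\lambda^{(1)}\nearrow\ldots$ with $\lambda^{(n)}\in\Pa_n$. Say that it is \textit{uniform at time $n$} if $\lambda^{(n)}$ is uniformly distributed on $\Pa_n$. The Plancherel measures are the marginals of a classical growth process~\cite{Kerov}. The \textit{uniform growth problem}, which to our knowledge goes back to Pittel~\cite{Pittel}, asks whether the same is true of the uniform measures. Our main result gives a positive answer from some time onwards.

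\begin{thm}\label{thm:growth}
There exist an integer $n_0$ and a Markov growth process which is uniform at every time $n\geq n_0$.
\end{thm}

The value of $n_0$ given by the proof is very large, and we make no claim about $n<n_0$. Two consequences are immediate. First, if a property of diagrams is preserved by adding boxes, then the proportion of $\Pa_n$ having it is non-decreasing for $n\geq n_0$. Second, a growth process visits an antichain at most once, so every antichain $\mathcal A$ of partitions of size at least $n_0$ satisfies the LYM inequality $\sum_{\lambda\in\mathcal A}1/p(|\lambda|)\leq1$.

Let $\G_n$ be the bipartite graph on $V_n=\Pa_n\cup\Pa_{n+1}$ whose edges are the pairs $\lambda\nearrow\mu$. Its degrees are at most $n+1$. Write $N(A)$ for the set of neighbours of a set $A$ in $\G_n$. Theorem~\ref{thm:growth} is equivalent to the following \textit{normalized matching property}.

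\begin{thm}\label{thm:NMP}
For all sufficiently large $n$ and all $A\subset\Pa_n$, we have
\[
\frac{|N(A)|}{p(n+1)}\geq\frac{|A|}{p(n)}\,.
\]
\end{thm}

Both theorems are proved in Section~\ref{subsec:critical}. The inequality does not hold in distributive lattices in general. It already fails for diagrams with at most three rows: the diagram $(1,1,1)$ is one of three of size $3$, and it lies below only one of the four of size $4$.

Our starting point is the construction of the birth Mallows process by Corsini~\cite{Corsini}. He writes the measure proportional to $q^{\mathrm{Inv}(\sigma)}$ in independent coordinates, treats $q$ as time, and runs each coordinate as a birth process whose rates are found by solving the forward equation. We do the same for the measure proportional to $q^{|\lambda|}$, under which the multiplicities $m_k$ are independent. A birth in coordinate $k$ adds $k$ boxes, so we split it into $k$ moves of one box. We then divide by the total jump rate, so that time counts boxes. This disturbs the forward equation, and we repair the disturbance with further birth processes. Iterating gives a flow on $\G_n$ which is uniform up to a polynomially small error, except at some degenerate partitions.

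To remove the error, we show that a worst counterexample to Theorem~\ref{thm:NMP} would contain almost no degenerate partitions, and we apply the next result. For $S\subset V_n$, let $\partial S$ be the set of vertices of $S$ with a neighbour outside $S$.

\begin{thm}\label{thm:iso}
For all sufficiently large $n$, every $S\subset V_n$ with $|V_n\setminus S|\geq p(n)$ satisfies $|\partial S|\geq n^{-11}|S|$.
\end{thm}

Section~\ref{sec:flows} constructs the flow. Section~\ref{sec:graph} studies the graph $\G_n$: it proves Theorem~\ref{thm:iso}, treats the degenerate partitions, and deduces Theorems~\ref{thm:growth} and~\ref{thm:NMP}. Section~\ref{sec:conclusion} lists some open questions.

\subsection{Related work}

Growth processes with uniform marginals were constructed for subtrees of regular trees by Luczak and Winkler~\cite{LW}, and for permutations with a given number of inversions by Acan and Pittel~\cite{AP}. The latter process moves in a product of chains, where the normalized matching property follows from the product theorem of Harper~\cite{Harper} and Hsieh and Kleitman~\cite{HK}. That theorem does not cover Young's lattice.

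For partitions, the closest work we know is by Yakubovich~\cite{Yak}. His Markov chain adds a rectangular block at each step. It skips sizes, and it is uniform on $\Pa_n$ conditionally on visiting size $n$. On the extremal side, the linear algebra method of Stanley and Proctor~\cite{Proctor,Stanley80,Stanley88} gives $|N(A)|\geq|A|$ for $A\subset\Pa_n$. Theorem~\ref{thm:NMP} improves this by the factor $p(n+1)/p(n)$, which is best possible.

We borrow several tools besides the idea of~\cite{Corsini}. The use of independent geometric multiplicities is due to Fristedt~\cite{Fristedt}. The iteration of Section~\ref{sec:flows} is modelled on the usual construction of a parametrix. The proof of Theorem~\ref{thm:iso} combines the canonical paths of Jerrum and Sinclair~\cite{JS} with the mountain climbing lemma~\cite{GPY}; Morris and Sinclair~\cite{MS} used canonical paths under a similar linear constraint. Lemma~\ref{lem:down}(c) is a weighted form of the commutator argument of~\cite{Proctor,Stanley88}.

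\section{Constructing nearly uniform flows}\label{sec:flows}

From now on $n$ is sufficiently large, $h=\sqrt n$ and $\beta=p(n)/p(n+1)$. The Hardy--Ramanujan formula~\cite{HR} states that, for a constant $c_1$,
\begin{equation}\label{eq:HR}
p(n)=\frac{e^{\pi\sqrt{2n/3}}}{4\sqrt3\,n}\left(1+\frac{c_1}{\sqrt n}+O\Big(\frac1n\Big)\right).
\end{equation}
Hence $1-\beta\sim\pi/\sqrt{6n}$, and so
\begin{equation}\label{eq:beta}
1-2/h\leq\beta\leq1-1/h\,.
\end{equation}
We write $a\lesssim b$ if $a\leq b(\log n)^C$ for a constant $C$. A quantity is \textit{negligible} if it is $O(n^{-C})$ for every $C$. Constants never depend on $n$, on an index $k$, or on the partition or set being considered.

Give each vertex of $\Pa_n$ the weight $w=1$ and each vertex of $\Pa_{n+1}$ the weight $w=\beta$, so that both sides of $\G_n$ have total weight $p(n)$. The degenerate partitions are those in
\[
\Zf=\big\{\lambda\in V_n:d(\lambda)\leq h/\log^{14}n\big\}
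\quad\text{or}\quad
\Zl=\big\{\lambda\in V_n:\max(\lambda_1,\ell(\lambda))\geq h\log^5n\big\}\,.
\]
Set $Z(\Pa_n)=\Zf$ and $Z(\Pa_{n+1})=\Zf\cup\Zl$. A \textit{flow} is a real function $f$ on edges. For a vertex $x$ of $\G_n$, we write $f(x)$ for the sum of $f$ over the edges of $\G_n$ at $x$. The goal of this section is the following result.

\begin{prop}\label{prop:flow}
Let $X$ be one side of $\G_n$, let $Y$ be the other, and let $Z=Z(X)$. There is a flow $f$ on $\G_n$, with values in $[0,2]$, such that
\begin{itemize}
\item[(i)] $f(x)\geq w(x)-n^{-20}$ for all $x\in X\setminus Z$;
\item[(ii)] $f(y)\leq w(y)+n^{-20}$ for all $y\in Y\setminus Z$;
\item[(iii)] $f(y)-f(e)\leq w(y)-n^{-2}$ for all $y\in Y\setminus Z$ and all edges $e$ at $y$.
\end{itemize}
\end{prop}

\subsection{From birth rates to flows}\label{subsec:birth}

Let $\nu\oplus i$ be the partition $\nu$ with an extra part $i$, where $\nu\oplus0=\nu$. Every cover relation of Young's lattice has the form $\nu\oplus i\nearrow\nu\oplus(i+1)$ for a unique pair $(\nu,i)$ with $i\geq0$. We write $f_i(\nu)$ for the value of a flow on this edge. For a function $F$ on partitions, let $B_0F=F$. For $k\geq1$, let $B_kF(\nu\oplus k)=F(\nu)$, and let $B_kF(\lambda)=0$ if $m_k(\lambda)=0$. The total flow leaving a partition upwards, and the total flow entering it from below, are
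\[
\Out=\sum_{i\geq0}B_if_i
\qquad\text{and}\qquad
\In=\sum_{i\geq0}B_{i+1}f_i\,.
\]

Let $L=\lceil h\log^{15}n\rceil$ and let $q\in(0,1)$, to be chosen below. We work with functions of $m=(m_1,\ldots,m_L)\in\mathbb Z_{\geq0}^L$, which we also view as functions on partitions. Given such functions $v=(v_1,\ldots,v_L)$, define a flow by
\[
f_i[v]=\sum_{i<k\leq L}q^{k-i}v_k\,,
\]
and write $\Out[v]$ and $\In[v]$ for its totals. Here $q^kv_k$ plays the role of the birth rate of $m_k$, and such a birth is spread over the moves $0\to1\to\cdots\to k$.

\begin{lemma}\label{lem:div}
We have $q^{-1}\In[v]-\Out[v]=\Div[v]$, where $\Div[v]=\sum_{k=1}^L(B_k-q^k)v_k$.
\end{lemma}

\begin{proof}
The left-hand side equals $\sum_{k=1}^LB_k(q^{-1}f_{k-1}-f_k)-f_0$. By definition, $q^{-1}f_{k-1}-f_k=v_k$ and $f_0=\sum_kq^kv_k$.
\end{proof}

Let $\xi_1,\ldots,\xi_L$ be independent with $\Prob(\xi_k=j)=(1-q^k)q^{kj}$ for $j\geq0$, and write $\E g=\E[g(\xi)]$. If $m$ has the law of $\xi$ and each $m_k$ increases at rate $q^kv_k$, then the forward equation says that the logarithmic derivative of the law of $m$ is $\Div[v]$. The next lemma solves this equation for the rates. For $g$ of polynomial growth, define $Tg=(T_1g,\ldots,T_Lg)$ by
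\begin{align*}
T_kg(m)=\frac{1}{1-q^k}\,\E\Big[&g(\xi_1,\ldots,\xi_{k-1},\xi_k+m_k+1,m_{k+1},\ldots,m_L)\\
&-g(\xi_1,\ldots,\xi_{k-1},\xi_k,m_{k+1},\ldots,m_L)\Big]\,.
\end{align*}
Note that $T_kg$ does not depend on $m_1,\ldots,m_{k-1}$.

\begin{lemma}\label{lem:solve}
We have $\Div[Tg]=g-\E g$.
\end{lemma}

\begin{proof}
Let $g_k(m)=\E[g(\xi_1,\ldots,\xi_{k-1},m_k,\ldots,m_L)]$, so that $g_1=g$ and $g_{L+1}=\E g$. Fix $m_{k+1},\ldots,m_L$, and view $\delta=g_k-g_{k+1}$ and $z=T_kg$ as functions of $b=m_k$. Then $z(b)=\sum_{j\geq0}q^{kj}\delta(b+1+j)$. This series vanishes at $b=-1$, since $\E[\delta(\xi_k)]=0$, and it satisfies $z(b-1)-q^kz(b)=\delta(b)$ for all $b\geq0$. Thus $(B_k-q^k)T_kg=g_k-g_{k+1}$, and we sum over $k$.
\end{proof}

For $g=\sum_kkm_k$ we obtain $v_k=k(m_k+1)/(1-q^k)$. With $L=\infty$, this already gives an analogue of the birth Mallows process. Start from the empty partition and, at time $q\in[0,1)$, cross the edge $(\nu,i)$ at rate $q^{-1}f_i[v](\nu)$. By the computation above, the measures $q^{|\lambda|}\prod_k(1-q^k)$ solve the forward equations. These equations are triangular, so those measures are the marginals of the process.

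We will use a truncated form of these rates. Fix a smooth, concave, non-decreasing function $\phi_0$ on $[0,\infty)$ which is the identity on $[0,1]$ and is constant on $[2,\infty)$. Let
\[
\phi(y)=\begin{cases}L\phi_0(y/L)&\text{if }X=\Pa_n,\\ y&\text{if }X=\Pa_{n+1},\end{cases}
\qquad\text{and}\qquad
M=\sum_{k=1}^L\phi(km_k)\,.
\]
In both cases $\phi$ is subadditive, $\phi(y)\leq y$, and $|\phi^{(j)}(y)|\leq C_j\phi(y)/y^j$. Moreover, $\phi(y)/y^j$ is non-increasing for $j\geq1$. If $q=e^{-c/h}$ with $c$ fixed, then $\E M\sim\sum_{k\geq1}kq^k/(1-q^k)\sim\pi^2n/(6c^2)$. By continuity, we may therefore fix $q=e^{-c/h}$, with $c\in(1,2)$, such that $\E M=n+1$. For $k\leq L$ we then have
\begin{equation}\label{eq:q}
\frac{h}{2k}\leq\frac1{1-q^k}\leq1+\frac hk\lesssim\frac hk
\qquad\text{and}\qquad
\Prob(k\xi_k\geq y)\leq e^{-y/h}\,.
\end{equation}

Our basic rates are $u=h^{-3}TM$. Thus
\begin{equation}\label{eq:u}
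u_k=\frac{\E\big[\phi(k(m_k+1+\xi_k))-\phi(k\xi_k)\big]}{h^3(1-q^k)}
\qquad\text{and}\qquad
\Div[u]=\frac{M-n-1}{h^3}\,.
\end{equation}
Let $\Delta_k$ be the forward difference in the variable $m_k$. The properties of $\phi$ give, for each fixed $j\geq0$,
\begin{equation}\label{eq:uupper}
|\Delta_k^ju_k|\lesssim\frac{\phi(k(m_k+1))}{kh^2}(m_k+1)^{-j}\leq\frac{(m_k+1)^{1-j}}{h^2}\,.
\end{equation}
The event $k\xi_k\leq L/2$ has probability at least $1/2$. On this event, $\phi(y+k\xi_k)-\phi(k\xi_k)\geq\phi(y)/4$ for all $y\geq0$. Hence
\begin{equation}\label{eq:ulower}
u_k\geq\frac{\phi(k(m_k+1))}{16kh^2}\geq\frac1{16h^2}\,,
\qquad\text{and}\qquad
f_i[u]\geq\frac{c_0}{h}\quad\text{for }i\leq L/2\,,
\end{equation}
where $c_0>0$ is a constant. The last bound comes from the terms with $i<k\leq i+h$.

\subsection{A class of smooth functions}\label{subsec:class}

We want to divide the rates $u$ by $R=\Out[u]$. To control the resulting errors, we measure how much a function depends on each coordinate. Set
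\[
a_k=\frac1{\sqrt{kh}}\,,\qquad
\varepsilon_k(m)=a_k\Big(1+\frac{\phi(km_k)}h\Big),\qquad
\Lambda(m)=\log\Big(n+\sum_{k=1}^Lm_k\Big)+\sum_{k=1}^L\varepsilon_k(m)\,.
\]
Note that $\sum_{k\leq L}a_k\lesssim1$. Since $\Lambda\geq\log n$, constants and powers of $\log n$ can be absorbed into powers of $\Lambda$. For $\alpha\in\mathbb Z_{\geq0}^L$, write $\Delta^\alpha=\prod_j\Delta_j^{\alpha_j}$ and $J(\alpha)=\{j:\alpha_j>0\}$.

\begin{deft}
A function $F$, which may depend on $n$, belongs to $\Cl(K)$ if for every $s\geq0$ there is a constant $C_s$ such that, at every point $m$ and for all $\alpha$ with $\sum_j\alpha_j\leq s$,
\[
|\Delta^\alpha F|\leq K\Lambda^{C_s}\prod_{j\in J(\alpha)}\frac{\varepsilon_j}{(m_j+1)^{\alpha_j}}\,.
\]
It belongs to $\Cl_k(K)$ if the same holds with the product taken over $J(\alpha)\cup\{k\}$.
\end{deft}

For a family of functions, the constants $C_s$ are understood to be uniform over the family.

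\begin{lemma}\label{lem:rules}
The following rules hold.
\begin{itemize}
\item[(a)] $\Cl(K)\cdot\Cl(K')\subset\Cl(KK')$ and $\Cl(K)\cdot\Cl_k(K')\subset\Cl_k(KK')$.
\item[(b)] Let $F\in\Cl(K)$, and let $z$ be a function of $m_k$ with $|\Delta_k^jz|\lesssim K'(m_k+1)^{1-j}$ for each fixed $j\geq0$. Then $z\Delta_kF\in\Cl_k(KK')$. In particular, $\Delta_kF\in\Cl_k(K)$.
\item[(c)] If $F\in\Cl_k(K)$, then $B_kF\in\Cl_k(K)$.
\item[(d)] If $F_k\in\Cl_k(K)$ for all $k\leq L$, then $\sum_kF_k\in\Cl(K)$.
\item[(e)] If $F\in\Cl(1)$ and $\psi:\mathbb R\to\mathbb R$ satisfies $\|\psi^{(j)}\|_\infty\lesssim1$ for each fixed $j\geq0$, then $\psi(F)\in\Cl(1)$.
\item[(f)] If $g\in\Cl(K)$, then $T_kg\in\Cl_k(Kh/k)$ and $|\E g|\lesssim K$.
\end{itemize}
\end{lemma}

\begin{proof}
Changing $m_j$ by one changes each of $m_j+1$, $\varepsilon_j$ and $\Lambda$ by a factor at most $1+L/h\lesssim1$. Hence the classes are stable under a bounded number of forward shifts. Rules (a) and (b) now follow from the Leibniz rule for differences, where a repeated factor $\varepsilon_j$ is bounded by $\Lambda$.

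For (c), at a point with $m_k\geq1$ the differences of $B_kF$ are shifted differences of $F$. At a point with $m_k=0$, expand $\Delta_k^{\alpha_k}$ into a bounded number of terms. Each term carries the factor $\varepsilon_k$, because $F\in\Cl_k(K)$, and the required factor $(m_k+1)^{-\alpha_k}$ equals $1$.

For (d), at most $s$ indices $k$ lie in $J(\alpha)$. Every other term carries an extra factor $\varepsilon_k$, and these factors sum to at most $\Lambda$.

For (e), we use induction on $s$, for all $F$ and $\psi$ at once. The case $s=0$ is clear. For the inductive step, write
\[
\Delta_k\psi(F)=\Delta_kF\int_0^1\psi'(F+y\Delta_kF)\,dy\,.
\]
The function $F+y\Delta_kF$ is a convex combination of $F$ and a shift of $F$, so it lies in $\Cl(1)$. The Leibniz rule and the induction hypothesis give the bound for $s+1$.

For (f), let $W_j=1+j(1+\xi_j)/h$ and $\Xi=\log(2+\sum_j\xi_j)+\sum_ja_jW_j$. By \eqref{eq:q} and Minkowski's inequality, each fixed moment of $W_j$ and of $\Xi$ is $\lesssim1$. Since $\Lambda(\xi)\leq\log n+\Xi$, we get $|\E g|\lesssim K$. Next, let $m'$ be obtained from $m$ by replacing $m_j$ with $\xi_j$ for $j<k$, and $m_k$ with any value at most $\xi_k+m_k+1$. By subadditivity of $\phi$,
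\begin{equation}\label{eq:mprime}
\varepsilon_k(m')\leq W_k\varepsilon_k(m)\qquad\text{and}\qquad\Lambda(m')\leq\Lambda(m)+\Xi\,.
\end{equation}
We bound $\Delta^\alpha T_kg$, and may assume that $J(\alpha)\subset\{k,\ldots,L\}$.

If $\alpha_k\geq1$, then $(1-q^k)\Delta^\alpha T_kg(m)=\E[\Delta^\alpha g(m')]$ with $m'_k=\xi_k+m_k+1\geq m_k$. The bound follows from \eqref{eq:q} and \eqref{eq:mprime}. If $\alpha_k=0$, then $(1-q^k)\Delta^\alpha T_kg(m)$ is the expectation of the sum of $\Delta_k\Delta^\alpha g(m')$ over $\xi_k\leq m'_k\leq\xi_k+m_k$. Each term carries the factor $\varepsilon_k(m')/(m'_k+1)$, and these factors sum to at most $2\Lambda(m)W_k\varepsilon_k(m)$. The bound follows in the same way.
\end{proof}

The next lemma contains the estimates that drive the iteration.

\begin{lemma}\label{lem:errors}
We have $R\in\Cl(1)$. Moreover, if $F\in\Cl(K)$, then
\[
\Out[TF]\in\Cl(Kh^{3/2}),\qquad
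F\,\Div[u]-\Div[Fu]\in\Cl(Kh^{-2}),\qquad
FR-\Out[Fu]\in\Cl(Kh^{-1/2})\,.
\]
\end{lemma}

\begin{proof}
Suppose that each $v_k$ lies in $\Cl_k(K'a_k)$ and does not depend on $m_1,\ldots,m_{k-1}$. Then
\[
\Out[v]=\sum_{k=1}^LI_kv_k,\qquad\text{where}\quad I_k=q^k+\sum_{1\leq i<k}q^{k-i}B_i1\,.
\]
For $i<k$, the constant function $1$ lies in $\Cl_i(1/a_k)$, since $\varepsilon_i\geq a_k$. Rules (c) and (d) give $I_k\in\Cl(1/a_k)$. Rules (a) and (d) then give $\Out[v]\in\Cl(K')$.

We have $\phi(k(m_k+1))\leq\phi(km_k)+L\lesssim h\varepsilon_k/a_k$. Since $a_k^2=1/(kh)$, the bound \eqref{eq:uupper} shows that $u_k\in\Cl_k(a_k)$. Hence $R\in\Cl(1)$. Similarly, rule (f) and the inequality $h/k\leq h^{3/2}a_k$ give the claim on $\Out[TF]$.

For any function $z$, we have $FB_kz-B_k(Fz)=B_k(z\Delta_kF)$. It follows that
\[
F\,\Div[u]-\Div[Fu]=\sum_{k=1}^LB_k(u_k\Delta_kF),
\qquad
FR-\Out[Fu]=\sum_{i=1}^{L-1}B_i\big(f_i[u]\Delta_iF\big)\,.
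\]
The first sum lies in $\Cl(Kh^{-2})$ by \eqref{eq:uupper} and rules (b)--(d). Since $a_k\leq h^{-1/2}$, rule (d) gives $f_i[u]\in\Cl(h^{-1/2})$. The second sum therefore lies in $\Cl(Kh^{-1/2})$ by rules (a)--(d).
\end{proof}

\subsection{Changing the clock}\label{subsec:clock}

We now have the tools to construct the flow.

\begin{proof}[Proof of Proposition~\ref{prop:flow}]
Call a partition \textit{tame} if it belongs to $V_n\setminus Z$, or is obtained from an element of $V_n\setminus Z$ by deleting one part. If an edge $(\nu,i)$ of $\G_n$ has an endpoint outside $Z$, then $\nu$ is tame. We claim that, at tame partitions,
\begin{equation}\label{eq:tame}
\Lambda\lesssim1\qquad\text{and}\qquad(\log n)^{-15}\leq R\lesssim1\,.
\end{equation}
If $X=\Pa_n$, the first bound holds because $\phi\leq2L$. If $X=\Pa_{n+1}$, it holds because
\[
\sum_k\frac{a_kkm_k}{h}=h^{-3/2}\sum_k\sqrt k\,m_k\leq h^{-3/2}\sqrt{(n+1)\ell}\lesssim1\,.
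\]
The upper bound on $R$ then follows from $R\in\Cl(1)$. Finally, at most $2(n+1)/L$ parts exceed $L/2$, so \eqref{eq:ulower} gives $R\geq(c_0/h)(d-2(n+1)/L)$. Since $d\geq h/\log^{14}n-1$, this proves \eqref{eq:tame}.

\medskip
\noindent\textit{Step 1: the iteration.}
By rescaling a fixed smooth function, choose $\psi$ as in rule (e) with $\psi(y)=1/y$ for $y\geq(\log n)^{-15}$. Starting from $H_0=1$, define
\begin{align*}
F_j&=\psi(R)H_j\,,&g_j&=F_j\,\Div[u]-\Div[F_ju]\,,\\
v^{(j)}&=F_ju+Tg_j\,,&H_{j+1}&=F_jR-\Out[v^{(j)}]\,.
\end{align*}
If $H_j\in\Cl(h^{-j/2})$, then $F_j\in\Cl(h^{-j/2})$ by rules (a) and (e). Lemma~\ref{lem:errors} then gives $g_j\in\Cl(h^{-2-j/2})$ and $H_{j+1}\in\Cl(h^{-(j+1)/2})$. By induction, these inclusions hold for every fixed $j$.

Let $F$, $g$ and $v=Fu+Tg$ be the sums of $F_j$, $g_j$ and $v^{(j)}$ over $0\leq j<100$. By Lemma~\ref{lem:solve}, we have $\Div[v]=F\,\Div[u]-\E g$ everywhere. At tame partitions we have $F_jR=H_j$, so the sum for $\Out[v]$ telescopes, and
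\begin{equation}\label{eq:out}
\Out[v]=1-H_{100}=1+O(n^{-24})\,,\qquad F=\frac{1+o(1)}R\gtrsim1\,.
\end{equation}
Lemma~\ref{lem:div} and \eqref{eq:u} now show that, on $\Pa_{n+1}\setminus Z$,
\begin{equation}\label{eq:in}
\In[v]=\beta'-\sigma+O(n^{-24})\,,\qquad\text{where}\quad\sigma=\frac{qF\,(n+1-M)}{h^3}\geq0\,.
\end{equation}
Here $\beta'=q(1-\E g)=1+o(1)$ does not depend on the partition.

\medskip
\noindent\textit{Step 2: positivity.}
Since $g\in\Cl(h^{-2})$, rule (f) and \eqref{eq:ulower} show that, at tame partitions,
\[
|T_kg|\lesssim\frac{\varepsilon_k}{hk}=\frac{a_k\phi(km_k)}{kh^2}+(hk)^{-3/2}\lesssim h^{-1/2}u_k+(hk)^{-3/2}\,.
\]
For $k\geq h$, the last term is $O(h^{-1/2}u_k)$. The last terms with $k<h$ sum to $O(h^{-3/2})$. They contribute to $f_i[Tg]$ only if $i<h$, and in that case $f_i[u]\geq c_0/h$. Hence $|f_i[Tg]|\lesssim h^{-1/2}f_i[u]$ for all $i$. Together with \eqref{eq:out}, this shows that at tame partitions
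\begin{equation}\label{eq:pos}
f_i[v]=Ff_i[u]+f_i[Tg]\gtrsim f_i[u]\gtrsim1/n\qquad\text{for }i<L\,,
\end{equation}
while $f_i[v]=0$ for $i\geq L$.

Let $f=f[v]$ on the edges of $\G_n$ with an endpoint outside $Z$, and let $f=0$ on the other edges. Then $f\geq0$, and \eqref{eq:out} and \eqref{eq:in} give $f\leq2$.

\medskip
\noindent\textit{Step 3: identifying $\beta'$.}
Let $y=h\log^3n$. Call $\lambda\in V_n\setminus\Zf$ \textit{typical} if $km_k(\lambda)\leq y$ for all $k\geq1$. A typical partition has $\lambda_1\leq y$ and $\ell\leq2y\log n$. It therefore lies outside $Z$, and it has $M=|\lambda|$.

An element of $\Zf$ is determined by at most $h/\log^{14}n$ pairs $(k,m_k)$, so $|\Zf|=e^{o(h)}$. By deleting all parts equal to $k$, we see that at most $2(n+1)^2p(\lfloor n+1-y\rfloor)$ vertices have $km_k>y$ for some $k$. By \eqref{eq:HR}, the proportion of vertices which are not typical is thus negligible. Summing $f$ over each side of $\G_n$ gives
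\[
p(n)\big(1+O(n^{-24})\big)=p(n+1)\big(\beta'+O(n^{-24})\big)\,,
\]
so $\beta'=\beta+O(n^{-24})$.

\medskip
\noindent\textit{Step 4: conclusion.}
Suppose that $X=\Pa_n$. Then (i) and (ii) follow from \eqref{eq:out} and \eqref{eq:in}. Let $e=(\nu,i)$ be an edge at $\mu\in\Pa_{n+1}\setminus Z$. If $i<L$, then $f(e)\gtrsim1/n$ by \eqref{eq:pos}. If $i\geq L$, then $\mu$ has a part larger than $L$, so $n+1-M(\mu)\geq L$ and $\sigma(\mu)\gtrsim1/n$. In both cases (iii) holds.

Suppose that $X=\Pa_{n+1}$. Outside $Z$, all parts are smaller than $L$. Since $\phi$ is the identity, $\sigma$ vanishes on $\Pa_{n+1}\setminus Z$, and (i) follows from \eqref{eq:in}. Every edge at a vertex of $\Pa_n\setminus Z$ has $i<L$, so (ii) and (iii) follow from \eqref{eq:out} and \eqref{eq:pos}.
\end{proof}

\section{Properties of the graph between two ranks}\label{sec:graph}

In this section we prove Theorem~\ref{thm:iso}, show that sets of degenerate partitions have many neighbours, and combine these facts with Proposition~\ref{prop:flow}.

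\subsection{Isoperimetry}\label{subsec:iso}

We join every two vertices by a walk, in such a way that no vertex lies on too many walks.

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Fix $\lambda,\nu\in\Pa_n$. For $1\leq k\leq n$, let \textit{block} $k$ consist of $m_k(\lambda)$ groups of $k$ letters $-1$, followed by $m_k(\nu)$ groups of $k$ letters $+1$. Place the blocks in order around a circle, which then carries $2n$ letters with sum zero.

To an arc $I$ of letters we associate a partition $\pi(I)$. Each negative group contributes a part equal to its number of letters outside $I$, and each positive group contributes a part equal to its number of letters inside $I$. The empty arc gives $\lambda$ and the full circle gives $\nu$. Changing $I$ by one letter changes $\pi(I)$ by one box. Finally, $\pi(I)\in V_n$ exactly when the letters of $I$ sum to $0$ or $1$.

Cut the circle so that the partial sums $s_0=0,s_1,\ldots,s_{2n}=0$ are non-negative, and let $s_c$ be their maximum. Consider the pairs $(a,b)$ with $0\leq a\leq c\leq b\leq2n$ and $s_a=s_b$. Join two such pairs if both coordinates differ by exactly one. Suppose that $a$ and $b$ are interior to their ranges, and that they have $i$ and $j$ neighbours at which $s$ is larger. Then $(a,b)$ has degree $ij+(2-i)(2-j)$, which is even. Otherwise $s_a$ equals $0$ or $s_c$, and the degree is the product of the numbers of neighbours of $a$ and $b$ in their ranges. So the only pairs of odd degree are $(0,2n)$ and $(c,c)$, and these must be joined by a path.

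Along this path, let $I$ consist of the letters $1,\ldots,a$ and $b+1,\ldots,2n$, whose sum is $s_a-s_b=0$. In each step, one coordinate increases this sum by one and the other decreases it by one. We perform the increase first. This gives a walk from $\lambda$ to $\nu$ in $\G_n$.

We claim that a given vertex $\pi(I)$ lies on the walks of $O(n^8p(n))$ pairs $(\lambda,\nu)$. The partition $\pi(I^c)$ has size $n$ or $n-1$, so it takes at most $2p(n)$ values. If $I$ is empty or full, then $\pi(I)$ and $\pi(I^c)$ are $\lambda$ and $\nu$ in some order. Otherwise, record the indices of the blocks containing the first and last letters of $I$, the multiplicities of these indices in $\lambda$ and $\nu$, and the positions of the two letters in their blocks. There are $O(n^8)$ possible records. The record determines the contributions of these blocks to $\pi(I)$ and $\pi(I^c)$, and it determines which other blocks lie in $I$. After removing these contributions, we can read off all remaining multiplicities of $\lambda$ and $\nu$. This proves the claim.

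Attach each vertex of $\Pa_{n+1}$ to one of its neighbours. This extends the walks to all ordered pairs in $V_n$, and each vertex now lies on $O(n^{10}p(n))$ walks. Every walk from $S$ to its complement meets $\partial S$. Hence $|S|\,p(n)\leq|\partial S|\cdot O(n^{10}p(n))$, and the theorem follows.
\end{proof}

\subsection{Degenerate partitions}\label{subsec:degenerate}

We begin with sets in the lower side of $\G_n$.

\begin{lemma}\label{lem:up}
If $A\subset\Pa_n$ and $d(\lambda)\leq D$ for all $\lambda\in A$, then $|N(A)|\geq\big(1+\frac1{D+2}\big)|A|$.
\end{lemma}

\begin{proof}
Let $\theta=1/(D+3)$. Take $f_i=\theta$ for $i\geq1$ and $f_0(\nu)=1-\theta d(\nu\oplus1)$. For each $\lambda\in\Pa_n$ with $m_1(\lambda)=0$, add a further $\theta$ to the edge which lengthens its first row; this edge ends at a partition with $m_1=0$. The flow leaving each $\lambda\in\Pa_n$ is now exactly $1$.

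Let $\mu\in N(A)$. Then $d(\mu)\leq D+1$, so the flow is non-negative on all edges at $\mu$. If $m_1(\mu)\geq1$, the flow entering $\mu$ is $\theta(d(\mu)-1)+1-\theta d(\mu)=1-\theta$. Otherwise it is at most $\theta(d(\mu)+1)\leq1-\theta$. Hence $|A|\leq(1-\theta)|N(A)|$.
\end{proof}

For the upper side, let $r=\lceil h\log^2n\rceil$. The \textit{gaps} of a partition $\mu$ are the numbers $\gamma_j(\mu)=\mu_j-\mu_{j+1}$.

\begin{lemma}\label{lem:down}
Let $A\subset\Pa_{n+1}$, and suppose that one of the following holds:
\begin{itemize}
\item[(a)] every $\mu\in A$ has a gap of size at least $r$;
\item[(b)] every $\mu\in A$ has at least $\log^2n$ distinct parts larger than $r$;
\item[(c)] every $\mu\in A$ satisfies $d(\mu)(\mu_1+\ell(\mu))\leq n$.
\end{itemize}
Then $|N(A)|\geq\big(1-\frac1{2h}\big)|A|$.
\end{lemma}

\begin{proof}
For $i\geq0$, let $\rho_i=\min(1,e^{(i-r)/(4h)})$. Then $\rho_0$ is negligible and $\rho_{i+1}\leq e^{1/(4h)}\rho_i$.

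(a) Let $K_1,\ldots,K_{n+1}$ be independent non-negative random integers with $\Prob(K_j\leq i)=\rho_i$. Let $J(\mu)$ be the largest $j$ with $\gamma_j(\mu)\geq K_j$. It exists for $\mu\in A$, since $K_j\leq r$. If $\gamma_J(\mu)>K_J$, remove a box from row $J$. This decreases $\gamma_J$ by one and leaves the later gaps unchanged, so it does not change $J$. The resulting map into $N(A)$ is therefore injective.

The map is undefined at $\mu$ only if $\gamma_J=K_J$. If $\gamma_j\geq1$, then the conditional probability of this event given $J=j$ is $1-\rho_{\gamma_j-1}/\rho_{\gamma_j}\leq1/(4h)$. Also, $\Prob(\gamma_J=0)\leq(n+1)\rho_0$. Taking expectations gives $|N(A)|\geq(1-1/(4h)-(n+1)\rho_0)|A|$, which suffices.

(b) Let $Q_m(y)=\sum_{j=0}^m(-y)^j/j!$. Then $Q_0=1$, and $0\leq Q_m\leq1$ on $[0,1]$. For $m\geq1$, we have $Q_m'=-Q_{m-1}$ and $Q_m(1)\leq1/2$. Consider the non-negative flow $f_i=\rho_iF$, where
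\[
F(\nu)=\int_0^1\prod_{k\geq1}Q_{m_k(\nu)}(y\rho_{k-1})\,dy\,.
\]
By the fundamental theorem of calculus, at every partition we have
\[
\In=\sum_{k\geq1}\rho_{k-1}B_kF=1-\prod_{k\geq1}Q_{m_k}(\rho_{k-1})\leq1\,.
\]
It follows that $\Out=\rho_0F+\sum_{k\geq1}\rho_kB_kF\leq\rho_0+e^{1/(4h)}$ everywhere. On $A$, we have $\In\geq1-2^{-\log^2n}$. Hence $(1-2^{-\log^2n})|A|\leq(\rho_0+e^{1/(4h)})|N(A)|$, which suffices.

(c) Give the box in row $x$ and column $y$ the weight $(x-1)(y-1)$. On the real vector space with orthonormal basis the partitions, let $\mathsf U$ add a box in all possible ways, with coefficient the square root of its weight. Let $\mathsf D$ be the adjoint of $\mathsf U$. Two distinct partitions of the same size have a common upper cover if and only if they have a common lower cover. These covers are unique and involve the same two boxes. So $\mathsf{DU}-\mathsf{UD}$ is diagonal, and its entry at $\mu$ is the weight of the addable boxes minus that of the removable boxes.

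Let the removable boxes of $\mu\in A$ be $(x_j,y_j)$ for $1\leq j\leq d$, with $x_1<\ldots<x_d$, and set $x_0=y_{d+1}=0$. The addable boxes are $(x_j+1,y_{j+1}+1)$ for $0\leq j\leq d$, and $\sum_jx_j(y_j-y_{j+1})=n+1$. The entry at $\mu$ is therefore
\[
\sum_{j=1}^d\big(x_jy_{j+1}-(x_j-1)(y_j-1)\big)=-(n+1)+\sum_{j=1}^d(x_j+y_j-1)<0\,.
\]
Thus $\|\mathsf Dz\|^2>\|\mathsf Uz\|^2$ for every non-zero $z$ in the span of $A$. So $\mathsf D$ maps this span injectively into the span of $N(A)$, and $|N(A)|\geq|A|$.
\end{proof}

Say that a subset $A$ of one side \textit{expands} if $w(N(A))\geq(1+\frac1{2h})w(A)$. By \eqref{eq:beta}, the sets in Lemma~\ref{lem:down} expand, and so do the sets in Lemma~\ref{lem:up} when $D\leq h/10$.

\subsection{Critical sets}\label{subsec:critical}

Let $X$ be a side of $\G_n$. Call $A\subset X$ \textit{critical} if it maximizes $w(A)-w(N(A))$ over the subsets of $X$, and this maximum is positive. For $Z\subset V_n$, let $Z^j$ be the set of vertices within distance $j$ of $Z$ in $\G_n$. Say that $A$ \textit{avoids} $Z$ if $|A\cap Z^2|/|A|$ is negligible.

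\begin{lemma}\label{lem:local}
Let $A$ be critical, and let $Z,\widetilde Z\subset V_n$. Suppose that $A$ avoids $\widetilde Z$, and that every subset of $(A\cap Z^r)\setminus\widetilde Z$ expands. Then $A$ avoids $Z$.
\end{lemma}

\begin{proof}
For $A'\subset A$, let $A''=A\cap N(N(A'))$. The sets $N(A')$ and $N(A\setminus A'')$ are disjoint subsets of $N(A)$. Comparing the critical set $A$ with $A\setminus A''$ therefore gives
\[
w(N(A'))\leq w(N(A))-w(N(A\setminus A''))\leq w(A'')\,.
\]
Let $t_j=|A\cap Z^{2j}|/|A|$ and $\eta=|A\cap\widetilde Z|/|A|$. For $2j\leq r$, take $A'=(A\cap Z^{2j})\setminus\widetilde Z$. Then $A''\subset A\cap Z^{2j+2}$, so $(1+\frac1{2h})(t_j-\eta)\leq t_{j+1}$. Iterating gives $t_1\leq(1+\frac1{2h})^{-\lfloor r/2\rfloor}+r\eta$, which is negligible.
\end{proof}

\begin{prop}\label{prop:avoid}
Every critical set $A\subset X$ avoids $Z(X)$.
\end{prop}

\begin{proof}
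We first describe $\Zf^r$. Let $\mu$ be within distance $r$ of $\lambda\in\Zf$, so that $\sum_j|\mu_j-\lambda_j|\leq r$. Let $s=\lceil\log^8n\rceil$. At most $r/s$ rows have $|\mu_j-\lambda_j|\geq s$. The other rows of $\mu$ take at most $2s(d(\lambda)+1)$ values. Hence
\begin{equation}\label{eq:few}
d(\mu)\leq4h/\log^6n\qquad\text{for all }\mu\in\Zf^r\,.
\end{equation}
If $X=\Pa_n$, the proposition now follows from Lemmas~\ref{lem:up} and~\ref{lem:local}, with $\widetilde Z=\emptyset$.

Suppose that $X=\Pa_{n+1}$. We apply Lemma~\ref{lem:local} three times, using that one step in $\G_n$ changes each row and each gap by at most one.

First, let $Z_1$ be the set of vertices with a gap of size at least $2r$. Every element of $Z_1^r$ has a gap of size at least $r$. By Lemma~\ref{lem:down}(a), the set $A$ avoids $Z_1$.

Second, let $Z_2$ be the set of vertices with $\lambda_1\geq h\log^5n$. An element of $Z_2^r\setminus Z_1$ has at least $(h\log^5n-2r)/(2r)\geq\log^2n$ distinct parts larger than $r$. By Lemma~\ref{lem:down}(b), the set $A$ avoids $Z_2$. Transposing diagrams is an automorphism of $\G_n$, so the transpose of $A$ is also critical and avoids $Z_2$. Hence $A$ avoids $\Zl$.

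Third, by \eqref{eq:few}, every $\mu\in\Zf^r\setminus\Zl$ satisfies $d(\mu)(\mu_1+\ell(\mu))\leq8n/\log n\leq n$. By Lemma~\ref{lem:down}(c), the set $A$ avoids $\Zf$.
\end{proof}

We can now prove the two main theorems.

\begin{proof}[Proof of Theorem~\ref{thm:NMP}]
The inequality of the theorem is $w(N(A))\geq w(A)$. Suppose that it fails, so that there is a critical set $A_0\subset\Pa_n$.

If $A$ is a subset of one side and $A'$ is the complement of $N(A)$ in the other side, then $N(A')$ is disjoint from $A$. Since the sides have equal weight, it follows that $w(A')-w(N(A'))\geq w(A)-w(N(A))$. The two sides therefore have the same maximum, and $A_1=\Pa_{n+1}\setminus N(A_0)$ is critical.

The sets $A_0\cup N(A_0)$ and $A_1\cup N(A_1)$ are disjoint, so one of them has weight at most $p(n)$. Call it $S=A\cup N(A)$. Its complement has at least $p(n)$ elements, so $|\partial S|\geq n^{-11}|S|$ by Theorem~\ref{thm:iso}.

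Let $X$ be the side containing $A$, let $Z=Z(X)$, and let $f$ be the flow of Proposition~\ref{prop:flow}. We have $|S\cap Z|\leq(n+2)|A\cap Z^2|$, so $|S\cap Z|/|S|$ is negligible by Proposition~\ref{prop:avoid}. Let $\Sigma$ be the total flow on the edges between $A$ and $N(A)$. Summing over $A$ and using (i) gives
\[
\Sigma\geq w(A)-O(n^{-20})|S|\,.
\]
Every vertex of $\partial S$ lies in $N(A)$ and has an edge which is not counted in $\Sigma$. Summing over $N(A)$, and using (ii), (iii) and $0\leq f\leq2$, gives
\[
\Sigma\leq w(N(A))-n^{-2}|\partial S|+O(n^{-20})|S|\,.
\]
Hence $w(N(A))-w(A)\geq(n^{-13}-O(n^{-20}))|S|>0$. This contradicts the fact that $A$ is critical.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Choose $n_0$ so that Theorem~\ref{thm:NMP} holds for $n\geq n_0$. For such $n$, replace each vertex of $\Pa_n$ by $p(n+1)$ copies and each vertex of $\Pa_{n+1}$ by $p(n)$ copies. The resulting bipartite graph has sides of equal size, and Theorem~\ref{thm:NMP} gives Hall's condition. So it has a perfect matching. A uniform edge of this matching is a pair $\lambda\nearrow\mu$ in which both partitions are uniform.

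Start from a uniform $\lambda^{(n_0)}$, and use the conditional law of $\mu$ given $\lambda$ as the transition kernel at each time $n\geq n_0$. For $n<n_0$, obtain $\lambda^{(n)}$ from $\lambda^{(n+1)}$ by removing a box from its last row. Up to time $n_0$ the past is a function of the present, so the whole sequence is a Markov chain.
\end{proof}

\section{Conclusion and open questions}\label{sec:conclusion}

We have shown that the uniform measures on partitions of large integers are the marginals of one growth process. We end with three questions that our argument leaves open.

\subsection{Small ranks}

For each fixed $n$, the inequality of Theorem~\ref{thm:NMP} can be tested by a maximum flow computation. Our $n_0$ is far too large for this to close the remaining cases.

\begin{conj}
Theorem~\ref{thm:growth} holds with $n_0=0$.
\end{conj}

\subsection{Explicit transitions}

The flow of Section~\ref{sec:flows} is explicit, but the exact transition kernel comes from Hall's theorem.

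\begin{question}
Can the transitions in Theorem~\ref{thm:growth} be chosen so that they can be sampled exactly in expected time polynomial in $n$?
\end{question}

\subsection{Partitions in a rectangle}

Let $L(a,b)$ be the lattice of diagrams contained in an $a\times b$ rectangle. Stanley~\cite{Stanley80} asked whether it has a symmetric chain decomposition. Since it is rank-symmetric and rank-unimodal, the normalized matching property would imply this~\cite{Griggs}. The example in Section~\ref{sec:intro} shows that the property fails for $a=3$ and $b\geq4$. Our method needs many distinct parts, which suggests looking at large squares.

\begin{question}
Does $L(a,a)$ have the normalized matching property for all sufficiently large $a$?
\end{question}

\begin{thebibliography}{99}

\bibitem{AP} H.~Acan and B.~Pittel, \textit{On the connected components of a random permutation graph with a given number of edges}, J. Combin. Theory Ser. A, 120 (2013).

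\bibitem{Corsini} B.~Corsini, \textit{Continuous-time Mallows processes}, arXiv preprint, 2022.

\bibitem{Fristedt} B.~Fristedt, \textit{The structure of random partitions of large integers}, Trans. Amer. Math. Soc., 337 (1993).

\bibitem{GPY} J.~E. Goodman, J.~Pach, and C.~K. Yap, \textit{Mountain climbing, ladder moving, and the ring-width of a polygon}, Amer. Math. Monthly, 96 (1989).

\bibitem{Griggs} J.~R. Griggs, \textit{Sufficient conditions for a symmetric chain order}, SIAM J. Appl. Math., 32 (1977).

\bibitem{HR} G.~H. Hardy and S.~Ramanujan, \textit{Asymptotic formulae in combinatory analysis}, Proc. London Math. Soc., 17 (1918).

\bibitem{Harper} L.~H. Harper, \textit{The morphology of partially ordered sets}, J. Combin. Theory Ser. A, 17 (1974).

\bibitem{HK} W.~N. Hsieh and D.~J. Kleitman, \textit{Normalized matching in direct products of partial orders}, Stud. Appl. Math., 52 (1973).

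\bibitem{JS} M.~Jerrum and A.~Sinclair, \textit{Approximating the permanent}, SIAM J. Comput., 18 (1989).

\bibitem{Kerov} S.~V. Kerov, \textit{Transition probabilities for continual Young diagrams and the Markov moment problem}, Funct. Anal. Appl., 27 (1993).

\bibitem{LW} M.~Luczak and P.~Winkler, \textit{Building uniformly random subtrees}, Random Structures Algorithms, 24 (2004).

\bibitem{MS} B.~Morris and A.~Sinclair, \textit{Random walks on truncated cubes and sampling 0-1 knapsack solutions}, SIAM J. Comput., 34 (2004).

\bibitem{Pittel} B.~Pittel, \textit{On a likely shape of the random Ferrers diagram}, Adv. in Appl. Math., 18 (1997).

\bibitem{Proctor} R.~A. Proctor, \textit{Solution of two difficult combinatorial problems with linear algebra}, Amer. Math. Monthly, 89 (1982).

\bibitem{Stanley80} R.~P. Stanley, \textit{Weyl groups, the hard Lefschetz theorem, and the Sperner property}, SIAM J. Algebraic Discrete Methods, 1 (1980).

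\bibitem{Stanley88} R.~P. Stanley, \textit{Differential posets}, J. Amer. Math. Soc., 1 (1988).

\bibitem{Yak} Yu.~Yakubovich, \textit{Random growth of Young diagrams with uniform marginals}, lecture abstract.

\end{thebibliography}

\end{document}
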